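\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,booktabs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\RH}{\operatorname{RH}}
\newcommand{\spn}{\operatorname{span}}

\title{Vector fields on spheres over arbitrary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the sphere $x_1^2+\cdots+x_n^2=1$ over a field of characteristic not two is parallelizable if and only if $n\in\{1,2,4,8\}$ or $-1$ is a sum of fewer than $2n$ squares. Over the remaining fields, we express the number of independent algebraic vector fields in terms of the classical Adams spectral sequence, with the level of the field selecting a page. This covers all dimensions and all fields, apart from three values of the level when $n$ is a power of two. Using the operation $\psi^3-1$ on connective real K-theory, we deduce that the number of vector fields is roughly halved each time the level doubles, until it reaches the Radon--Hurwitz bound.
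\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The vector field problem asks how many everywhere independent tangent vector fields a sphere carries. It makes sense over any field $F$ of characteristic not two. Let $S^{n-1}_F$ be the affine quadric $x_1^2+\cdots+x_n^2=1$. Its tangent bundle is the stably free module defined by the unimodular row $x=(x_1,\dots,x_n)$, and we write $\spn S^{n-1}_F$ for the largest rank of a free direct summand. This paper studies how that number depends on $F$.

We first recall what is known. If $n$ is an odd multiple of $2^{4b+c}$ with $0\le c\le3$, put $\RH(n)=8b+2^c$. The Hurwitz--Radon matrices have integer entries, so the span is always at least $\RH(n)-1$. Over $\R$ equality holds by the theorem of Adams \cite{Ada62}, which completed work of Steenrod--Whitehead \cite{SW51}, Bott--Milnor \cite{BM58} and Kervaire \cite{Ker58}; the link with projective modules goes back to Swan \cite{Swa62}. Equality follows for all formally real fields, since a finitely generated one embeds in $\R$. At the other extreme, an elementary argument shows that the sphere is parallelizable if $x_1^2+\cdots+x_n^2$ is isotropic.

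The \emph{level} $s(F)$ is the least number of squares with sum $-1$. The fields left over are those with $n\le s(F)<\infty$. Here even the case of $S^2$ over $\Q_2$, a question of Zannier, was settled only recently. Ananyevskiy and Levine \cite{AL} proved that, for odd $n\ge3$, there is a nowhere vanishing vector field if and only if $s(F)<2n$. We know of no result on further vector fields over these fields beyond the Hurwitz--Radon bound.

Our approach has a parallel in work of Kong and Quigley \cite{KQ}. They find the classical pattern detected by $\psi^3-1$ in motivic homotopy groups over every field of characteristic not two. They compute over prime fields, control $\Q$ by its completions, and pass to other fields by base change; arithmetic conditions on the field decide which differentials occur. The obstruction to a vector field behaves similarly. Over $\Q$ the obstruction is controlled by the real place, and base change to $F$ erases exactly those Adams differentials whose length exceeds a bound given by $s(F)$. The operation $\psi^3-1$ then estimates the differentials which remain.

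\subsection{Summary of results}

The first result extends the theorem of Bott--Milnor and Kervaire to all fields.

\begin{thmx}\label{A}
Let $F$ be a field of characteristic not two. The tangent bundle of $S^{n-1}_F$ is trivial if and only if $n\in\{1,2,4,8\}$ or $s(F)<2n$.
\end{thmx}

Now let $n\ge3$ and suppose that $s(F)$ is finite, hence a power of two. Define $j$, $e$ and $a$ by
\[
2^{j-1}<n\le2^j,\qquad s(F)=2^{j+e},\qquad a=\nu(n),
\]
where $\nu$ is the dyadic valuation. The condition $s(F)<2n$ says that $e\le0$. For $1\le r\le n$, let $P^{n-1}_{n-r}$ be the stunted real projective space with cells in dimensions $n-r,\dots,n-1$. We call $(n,r)$ \emph{$e$-reducible} if the top homology class of $P^{n-1}_{n-r}$ survives to the $E_{e+1}$-page of the classical mod two Adams spectral sequence.

\begin{thmx}\label{B}
Let $e\ge1$. If $n$ is a power of two, assume that $e\ge4$ or $r\le n/2$. Then $S^{n-1}_F$ has $r-1$ everywhere independent vector fields if and only if $(n,r)$ is $e$-reducible.
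\end{thmx}

\begin{thmx}\label{C}
Let $e\ge1$, and assume that $e\ge4$ if $n$ is a power of two. Then $\spn S^{n-1}_F$ depends only on $n$ and $s(F)$, and the following hold.
\begin{enumerate}
\item If $e=1$ or $a\le3$, then $\spn S^{n-1}_F=2^a-1$.
\item If $a\ge4$ and $e\le a-1$, then
\[
2^{a-e+1}\le \spn S^{n-1}_F+1\le 2^{a-e+2}+2e-4.
\]
\item If $e\ge a-1$, then $\spn S^{n-1}_F=\RH(n)-1$.
\end{enumerate}
\end{thmx}

For example, $S^{47}_F$ has span $47$ in levels up to $64$, span $15$ in level $128$, and span $8$ in levels $512$ and above. Thus the Steenrod--Whitehead bound $2^a-1$, which is far from sharp over $\R$, is attained over suitable fields.

\begin{rem}
Two things are left open. First, if $n\ge16$ is a power of two and $s(F)\in\{2n,4n,8n\}$, we show that the sphere is not parallelizable, but Theorem \ref{B} only decides $r\le n/2$. Second, for $2\le e\le a-2$ we identify the span with a topological invariant and estimate it, but we do not give a closed formula.
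\end{rem}

\begin{rem}
The main tool is Vishik's isotropic localization \cite{Vis22}, and Lemma \ref{cyclic} is part of his calculation of isotropic motivic cohomology. Tanania \cite{Tan21,Tan25} related isotropic motivic spectra to the classical Adams spectral sequence, with $\rho$ as the deformation parameter over $\R$. This suggested Theorem \ref{B}. We need a version for a single quadric, over $\Q$ and over fields of finite level, and we prove it directly. The use of the motivic Freudenthal theorem for lifting problems in Stiefel varieties follows Gant and Williams \cite{GW}.
\end{rem}

\subsection{Outline}

Section \ref{Sec:Back} collects the results we quote. Section \ref{Sec:Coeff} computes isotropic coefficient rings in a range, and Section \ref{Sec:Tower} analyzes the resulting Adams--Novikov tower over $\Q$ and over fields of finite level. Section \ref{Sec:Top} estimates the classical differentials. The main theorems are proved in Section \ref{Sec:VF}, and Appendix \ref{Sec:Tab} lists some values.

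\subsection{Conventions}

\begin{enumerate}
\item We write $\Sph$ for the motivic sphere spectrum, $T=S^{2,1}$ and $\G=S^{1,1}$. Connectivity refers to the homotopy $t$-structure, so $S^{p,q}$ is $(p-q)$-connective.
\item We write $k_*(F)$ for mod two Milnor K-theory, $I\subset W(F)$ for the fundamental ideal, $\rho=[-1]$, and $\mathsf h=2+\rho\eta$.
\item Motivic spectra are defined over $\Q$ and base changed without comment. The real realization of $E$ is $E_\R$.
\item A field of level at least four has characteristic zero. Vector fields, and a representation of $-1$ as a sum of squares, are defined over a finitely generated subfield. We therefore assume that fields of finite level at least four are finitely generated over $\Q$. They then have finite cohomological dimension.
\end{enumerate}

\section{Background}\label{Sec:Back}

\subsection{Quadratic forms}

Fix $j\ge2$, put $d=2^{j-1}-1$, and let $X=X_j$ be the projective quadric of the form $2^j\langle1\rangle$.

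\begin{thm}[\cite{Lam05,Mor04,OVV07}]\label{forms}
Let $F$ have characteristic zero.
\begin{enumerate}
\item The form $2^m\langle1\rangle$ is isotropic if and only if it is hyperbolic, if and only if $s(F)<2^m$, if and only if $\rho^m=0$ in $k_m(F)$.
\item We have $(K^{MW}_*(F)/\mathsf h)_w\cong I^w$, where $I^w=W(F)$ for $w\le0$. Here $\rho$ acts by $-2$ and $\eta$ by inclusion. For $w\ge0$ we have $I^w/I^{w+1}\cong k_w(F)$.
\item The annihilator of $\rho^j$ in $k_*(F)$ is generated by norms from closed points of $X_F$. The kernel of $k_*(F)\to k_*(F(X))$ is $\rho^jk_*(F)$.
\end{enumerate}
\end{thm}

\subsection{Comparison theorems}

\begin{thm}\label{comp}
Let $F$ have characteristic zero.
\begin{enumerate}
\item \cite{Bac18} For $E\in SH(\Q)$, real realization identifies the colimit of the groups $\pi_{t-w,-w}(E)$ along $\rho$ with $\pi_t(E_\R)$.
\item \cite[Thm.~4]{Lev13} If $F$ has finite cohomological dimension and $E\in SH(F)$ is compact, then the map $\pi_{0,0}(f_NE)\to\pi_{0,0}(E)$ from the $N$-effective cover is zero for large $N$.
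\item \cite[Thm.~1]{ABH}, iterated. If a pointed motivic space $Y$ is weakly $S^{2k+1,k+1}$-cellular and $k\ge2$, then the fiber of $Y\to\Omega^\infty\Sigma^\infty Y$ has no homotopy sheaves below degree $2k-1$.
\item \cite{Mor12,AHW} Let $Z$ be smooth and affine. Vector bundles of rank $m$ on $Z$ are classified by $[Z,BGL_m]$. If $\dim Z<n$ and $n\ge3$, then $[Z,\A^n\setminus0]\to[\Sigma^\infty Z_+,S^{2n-1,n}]$ is bijective.
\end{enumerate}
\end{thm}

The class of weakly $A$-cellular spaces in (3) contains $A\wedge Z_+$ for smooth $Z$, and is closed under colimits and cofiber extensions.

\subsection{The isotropic sphere}

Let $\cX$ be the suspension spectrum of $\check C(X)_+$, where $\check C(X)$ is the \v Cech nerve, and put
\[
\cI=\cI_j:=\operatorname{cofib}(\cX\to\Sph).
\]
This is an idempotent commutative algebra. Smashing with it kills every Thom spectrum over a smooth scheme which maps to $X$. The inclusion $X_j\subset X_{j+1}$ gives a ring map $\cI_j\to\cI_{j+1}$. Since $X(\R)$ is empty, $\cI_\R=S^0$. We write
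\[
\Pi^F_{t,w}(E):=[\Sigma^t\G^{-w},\cI\wedge E]_F .
\]
Thus $t$ is the Milnor--Witt stem, $\rho$ raises $w$ by one, and $\eta$ lowers $w$ by one.

\subsection{Stunted projective spaces}\label{stunted}

For a classical spectrum $Y$, let $Y_m$ be the $m$-th stage of its canonical mod two Adams tower. Suppose that $Y$ is the cofiber of $\theta\colon S^{-1}\to Y'$, where $Y'$ has cells in negative dimensions. The top class of $Y$ survives to $E_{e+1}$ exactly when some element of $\pi_0(Y/Y_{e+1})$ has odd degree on the top cell. This degree lies in $\pi_0(S^0/S^0_{e+1})=\Z/2^{e+1}$, so the condition is equivalent to $\theta$ having Adams filtration at least $e+1$.

Let $W(n)$ be the Thom spectrum of $n-n\xi$ over $\R P^{r-1}$, where $\xi$ is the tautological line bundle. By \cite{Ati61}, its dual $DW(n)$ is $\Sigma^{1-n}P^{n-1}_{n-r}$, and the top class corresponds to the Thom class. Note that $e$-reducibility persists when $r$ or $e$ is decreased.

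\section{Isotropic coefficient rings}\label{Sec:Coeff}

In this section and the next, $F$ is either $\Q$ or a field of level $2^{j+e}$ with $e\ge0$.

\subsection{The zeroth stem}

Put
\[
\cR(F)=\Pi^F_{0,*}(\Sph),\qquad M(F)=\cR(F)/\eta,\qquad \Lambda=\Z[\rho,\eta]/(2+\rho\eta).
\]
Part (2) of the next lemma provides a substitute for the signature.

\begin{lem}\label{zero}
\begin{enumerate}
\item The ring $\cR(F)$ is a $\Lambda$-algebra, and $M(F)$ is the quotient of $k_*(F)$ by the annihilator of $\rho^j$. In particular $M(\Q)=\F_2[\rho]$.
\item Let $F$ have level $2^{j+e}$. Then $\cR_w(F)=0$ for large $w$, and $\rho^{e+1}=0$ in $\cR(F)$. There is a graded $\Lambda$-linear map $\sigma\colon\cR(F)\to\Lambda/\rho^{e+1}$ with $\sigma(1)=1$.
\end{enumerate}
\end{lem}

\begin{proof}
The zeroth stem of a smooth projective variety is generated by transfers from closed points \cite{AH11}. So $\cR(F)$ is $K^{MW}_*(F)$ modulo transfers from closed points of $X_F$. The transfer of $1$ from $F(\sqrt{-1})$ is $\mathsf h$. Hence $\cR_w(F)$ is a quotient of $I^w$, and Theorem \ref{forms}(3) identifies $M(F)$. For $w\ge3$ the group $k_w(\Q)\cong k_w(\R)$ is generated by $\rho^w$, which gives $M(\Q)$.

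In (2), $I^w=0$ for large $w$. Multiplication by $2^j$ kills transfers from $X_F$, so it defines maps $\cR_w(F)\to I^{w+j}$. These are injective, by descending induction on $w$. Indeed, if $y$ is in the kernel, then its image in $M(F)$ is killed by $\rho^j$ and is therefore zero. So $y=\eta y'$, and $y'$ is again in the kernel. Since $2^{j+e+1}=0$ in $W(F)$, it follows that $\rho^{e+1}=0$.

As $\rho^{j+e}\ne0$ in $k_*(F)$, we can choose an additive character
\[
\chi\colon W(F)/I^{j+e+1}\to\Q/\Z\qquad\text{with}\qquad\chi(2^{j+e})\ne0.
\]
For $y\in I^w$ with $0\le w\le e+1$, the element $\chi(2^jy)$ is killed by $2^{e+1-w}$. Moreover $\chi(2^j)$ has order exactly $2^{e+1}$. So we may define $\sigma(y)\in\Z/2^{e+1}$ by $\chi(2^jy)=\sigma(y)\chi(2^j)$, and $\sigma$ maps $I^w$ into the ideal $(2^{\max(w,0)})$. These ideals are the graded pieces of $\Lambda/\rho^{e+1}$, with $\rho$ acting by $-2$ and $\eta$ by inclusion.
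\end{proof}

\subsection{Motivic cohomology}

\begin{lem}\label{cyclic}
The graded $k_*(F)$-module $\Pi^F_{d,*}(H\Z/2)$ is cyclic.
\end{lem}

\begin{proof}
We work with mod two motives and put $H^{[m]}=\bigoplus_qH^{q+m,q}$. By the Beilinson--Lichtenbaum theorem \cite{Voe03}, $H^{[m]}(\cI)=0$ for $m\le1$, and $H^{[1]}(\cX)$ is the kernel of $k_*(F)\to k_*(F(X))$ up to a shift; see \cite[\S2]{OVV07}. This kernel is cyclic by Theorem \ref{forms}(3).

The Rost motive $R$ satisfies $R^\vee\otimes T^d\cong R$. It has unique nonzero maps $T^d\to R\to\Sph$, which are therefore dual to each other, and they induce a cofiber sequence
\[
\cX\otimes T^d\to R\to\cX
\]
\cite{Ros98}, \cite[\S4]{Voe03}. Let $J$ be the cofiber of $R\to\Sph$ and $K$ the cofiber of $T^d\to R$. The octahedral axiom gives cofiber sequences
\[
\Sigma\cX\otimes T^d\to J\to\cI,\qquad \cI\otimes T^d\to\cX\to K.
\]
The first term of the first sequence is $(d+1)$-connective, so $J$ and $\cI$ have the same $d$-th Milnor--Witt stem. Since $K\cong\Sigma J^\vee\otimes T^d$, this stem is $H^{[1]}(K)$. The second sequence identifies it with $H^{[1]}(\cX)$.
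\end{proof}

\subsection{Algebraic cobordism}

Choose polynomial generators $a_i\in\pi_{2i,i}MGL$ of the Lazard ring as in \cite{Hoy15}. Thus $MGL/(a_1,a_2,\dots)\simeq H\Z$, and each $a_{2^k-1}$ has even Chern numbers. Let $N_*$ be the polynomial algebra over $\F_2$ on those $a_i$ for which $i+1$ is not a power of two, with $a_i$ in degree $i$.

\begin{prop}\label{MGL}
The product map
\[
N_u\otimes M_{w+u}(F)\to\Pi^F_{u,w}(MGL)
\]
is bijective for $u<d$ and surjective for $u=d$.
\end{prop}

\begin{proof}
Put $\cB=\cI\wedge MGL$, and write $\pi_u$ for the whole $u$-th Milnor--Witt stem. Then $\pi_0\cB=M(F)$, so $2=0$ in $\cB$. The ideal of classes with even Chern numbers is generated by $2$ and the classes of smooth quadrics of dimension $2^k-1$, $k\ge1$. For $k<j$ we may take these quadrics inside $X$, and then their classes vanish in $\cB$. So $a_{2^k-1}=0$ in $\cB$ for $1\le k<j$.

Let $\cB'$ be the quotient of $\cB$ by the generators of $N_*$. Then
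\[
\cI\wedge H\Z/2\simeq\cB'/(2,a_1,a_3,a_7,\dots).
\]
Dividing by $a_i$ with $i>d$ does not change $\pi_u$ for $u\le d$. Dividing a $\cB$-module by one of the null elements $2,a_1,\dots,a_d$ in this list adds a copy of the module, shifted in stem by $1,2,\dots,2^{j-1}$ respectively. Every integer has a unique binary expansion, so up to shifts of weight
\[
\pi_d(\cI\wedge H\Z/2)\cong\bigoplus_{u=0}^d\pi_u\cB'
\]
as $k_*(F)$-modules. A cyclic graded module over $k_*(F)$ is indecomposable, and $\pi_0\cB'=M(F)\ne0$. Lemma \ref{cyclic} therefore gives $\pi_u\cB'=0$ for $0<u\le d$.

It remains to restore, one at a time, the finitely many generators of $N_*$ of degree at most $d$. Let $E$ be an intermediate quotient of $\cB$. Suppose that the polynomial algebra over $M(F)$ on the remaining generators maps to $\pi_u(E/a_i)$ bijectively for $u<d$ and surjectively for $u=d$. These classes lift to $E$. Hence the sequence
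\[
\pi_{u-i}E\xrightarrow{a_i}\pi_uE\to\pi_u(E/a_i)\to0
\]
is exact for $u\le d$, and its first map is injective for $u<d$. Induction on $u$ gives the same statement for $E$, with $a_i$ adjoined.
\end{proof}

\section{The isotropic Adams--Novikov tower}\label{Sec:Tower}

Let $C\in SH(\Q)$ be built from finitely many cells $T^i$ with $-d\le i<0$, and let $\theta\in\pi_{-1,0}(C)$. Let $\overline{MGL}$ be the fiber of $\Sph\to MGL$, and put
\[
C_m=\overline{MGL}^{\wedge m}\wedge C,\qquad K_m=C_m/C_{m+1}=MGL\wedge C_m .
\]

\begin{thm}\label{tower}
Let $F$ have level $2^{j+e}$.
\begin{enumerate}
\item If $\rho\theta=0$ in $\Pi^F_{-1,1}(C)$, then $\theta_\R$ has Adams filtration at least $e+1$.
\item If $\theta_\R$ has Adams filtration at least $e+1$, then $\rho\theta$ lifts to $\Pi^F_{-1,1}(C_N)$ for every $N$.
\end{enumerate}
\end{thm}

The tower realizes to the $MO$-based Adams tower of $C_\R$. This defines the usual mod two Adams filtration, because $MO$ is a wedge of suspensions of $H\Z/2$.

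Since $\pi_{2*-1,*}MGL=0$, the layer $K_m$ is a sum of spectra $\Sigma^{-m}T^i\wedge MGL$ with $i\ge m-d$. By Proposition \ref{MGL}, there are $\F_2$-vector spaces $G_{m,t}$, independent of $F$, and natural $M(F)$-linear maps
\begin{equation}\label{layers}
G_{m,t}\otimes M_{w+t+m}(F)\to\Pi^F_{t,w}(K_m)
\end{equation}
which are bijective for $t<0$ and surjective for $t=0$.

\subsection{$\Q$}

\begin{lem}\label{rational}
\begin{enumerate}
\item We have $\Pi^\Q_{-1,-e}(C/C_{e+1})=0$.
\item If $\theta_\R$ has Adams filtration at least $e+1$, then $\theta$ is divisible by $\rho^e$ in $\Pi^\Q_{-1,*}(C/C_N)$ for every $N>e$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \eqref{layers}, since $M(\Q)$ vanishes in negative degrees. As $M(\Q)=\F_2[\rho]$, we also obtain
\begin{equation}\label{modrho}
\Pi^\Q_{t,w}(K_m/\rho)=0\qquad\text{if }t\le0\text{ and }w+t+m\ne0.
\end{equation}
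Taking $t=0$ shows that $\rho$ is injective on $\Pi^\Q_{-1,w}(C/C_{e+1})$ for all $w\ge0$. By Theorem \ref{comp}(1), real realization is then injective on $\Pi^\Q_{-1,0}(C/C_{e+1})$. So $\theta$ vanishes in this group, and it lifts to $\Pi^\Q_{-1,0}(C_{e+1}/C_N)$. Taking $t=-1$ in \eqref{modrho} shows that every element of $\Pi^\Q_{-1,w}(C_{e+1}/C_N)$ is divisible by $\rho$ when $w>-e$. Apply this $e$ times.
\end{proof}

\subsection{Fields of finite level}

\begin{lem}\label{kernel}
Let $F$ have level $2^{j+e}$, and put $Q=C/C_N$. The kernel of
\[
\Pi^\Q_{-1,*}(Q)\to\Pi^F_{-1,*}(Q)
\]
consists exactly of the multiples of $\rho^{e+1}$.
\end{lem}

\begin{proof}
These multiples lie in the kernel by Lemma \ref{zero}(2). For the converse, we imitate $F$ by a spectrum over $\Q$.

The graded $\F_2[\rho]/\rho^{e+1}$-module $M(F)$ is a direct sum of cyclic modules. Let these have generators $m_\lambda$ of degree $w_\lambda$ and annihilators $(\rho^{e_\lambda})$. One generator is $m_0=1$. Choose lifts $\tilde m_\lambda\in\cR(F)$ with $\tilde m_0=1$. They generate $\cR(F)$ over $\Lambda$, because they do so modulo $\eta$ and $\cR_w(F)=0$ for large $w$. Hence there are relations
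\begin{equation}\label{rel}
\rho^{e_\lambda}\tilde m_\lambda-\eta\sum_\mu c_{\lambda\mu}\tilde m_\mu=0,\qquad c_{\lambda\mu}\in\Z[\rho,\eta].
\end{equation}
Let $\cN\in SH(\Q)$ be the cofiber of the map
\[
\bigoplus_\lambda\G^{-w_\lambda-e_\lambda}\to\bigoplus_\lambda\G^{-w_\lambda}
\]
whose matrix is given by \eqref{rel}. Let $\iota\colon\Sph\to\cN$ be the cell indexed by $0$. The elements $\tilde m_\lambda$ define a map $\cN\to\cI$ over $F$. Since $\sigma$ is $\Lambda$-linear, the elements $\sigma(\tilde m_\lambda)$ define a map $\cN\to\cI/\rho^{e+1}$ over $\Q$. Both maps send $\iota$ to the unit. They induce natural transformations
\[
\Pi^F(E)\xleftarrow{\ \alpha\ }\Pi^\Q(E\wedge\cN)\xrightarrow{\ \beta\ }\Pi^\Q(E/\rho^{e+1}).
\]

The element $\eta$ acts by zero on $K_m$, and $\rho$ acts injectively on $\Pi^\Q_{t,*}(K_m)$ for $t<0$. Therefore
\[
\Pi^\Q_{t,*}(K_m\wedge\cN)\cong\bigoplus_\lambda\Pi^\Q_{t,*}(K_m)/\rho^{e_\lambda}\qquad(t\le0),
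\]
and $\alpha$ multiplies the summand indexed by $\lambda$ by $m_\lambda$. By \eqref{layers}, $\alpha$ is bijective for $t<0$ and surjective for $t=0$ when $E=K_m$. The five lemma gives the same statement for $E=Q$.

If $y\in\Pi^\Q_{-1,*}(Q)$ vanishes over $F$, then $\alpha(y\wedge\iota)=0$, and so $y\wedge\iota=0$. Applying $\beta$ shows that $y$ vanishes in $\Pi^\Q_{-1,*}(Q/\rho^{e+1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tower}]
In (1), Lemmas \ref{kernel} and \ref{rational}(1) give $\rho\theta=0$ in $\Pi^\Q_{-1,1}(C/C_{e+1})$. Real realization takes $\rho$ to $\pm1$, so $\theta_\R$ lifts to $(C_{e+1})_\R$. In (2), Lemmas \ref{rational}(2) and \ref{kernel} give $\rho\theta=0$ in $\Pi^F_{-1,1}(C/C_N)$ for all $N>e$.
\end{proof}

\section{Differentials on stunted projective spaces}\label{Sec:Top}

This section is purely topological, and all spectra in it are $2$-completed. Recall that $a=\nu(n)$.

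\subsection{Lower bounds}

\begin{prop}\label{lower}
\begin{enumerate}
\item The pair $(n,r)$ is $1$-reducible if and only if $r\le2^a$.
\item If $1\le e\le a$ and $r\le2^{a-e+1}$, then $(n,r)$ is $e$-reducible.
\end{enumerate}
\end{prop}

\begin{proof}
The Thom class survives to $E_2$ if and only if the total Stiefel--Whitney class $(1+t)^{-n}$ equals $1$ in $\F_2[t]/t^r$. This proves (1).

For even $m$, the pairing $DW(m)\wedge DW(m)\to DW(2m)$ is commutative, because the swap on $m\xi\oplus m\xi$ is homotopic to the identity. If the Thom class $u$ of $W(m)$ survives to $E_k$, then $d_k(u^2)=2u\,d_k(u)=0$. So the Thom class of $W(2m)$ survives to $E_{k+1}$. Starting from $m=n/2^{e-1}$ gives (2).
\end{proof}

\subsection{Upper bounds}

\begin{prop}\label{upper}
Let $a\ge4$ and $1\le e\le a-1$, and put $v=2^{a-e+1}+e-3$. If $(n,r)$ is $e$-reducible, then $r\le\RH(2^v)\le2v+2$.
\end{prop}

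\begin{proof}
Put $W=W(n)$, $c=a-e-1$, $k=2^c$, and
\[
\Phi_l=\prod_{0\le i<l}(\psi^3-9^i).
\]
Let $f$ be the number of integers $0<i<r$ congruent to $0,1,2$ or $4$ modulo $8$. We must show that $f\le v$, which is equivalent to $r\le\RH(2^v)$.

\emph{Step 1: the action of $\Phi_l$.} We recall the calculation of \cite{Ada62}. The group $\widetilde{ko}{}^0(\R P^{r-1})$ is cyclic of order $2^f$, generated by $\lambda=\xi-1$, with $\lambda^2=-2\lambda$ and $\psi^3\lambda=\lambda$. The spin Thom class $u\in ko^0(W)$ satisfies
\[
\psi^3u=\Bigl(1+\frac{1-3^{n/2}}2\lambda\Bigr)u,\qquad\text{so that}\qquad\psi^3(\lambda u)=3^{n/2}\lambda u.
\]
Let $y\in ko^0(W)$ have odd degree on the bottom cell. Then $\Phi_l(y)$ is a unit multiple of
\[
2^a\prod_{0<i<l}(9^{n/4}-9^i)\,\lambda u .
\]
For $0<i<k$ we have $\nu(9^{n/4}-9^i)=3+\nu(i)$. So for $l=k$ the coefficient has valuation $a+4k-4-c=v$, and for $l>k$ its valuation is larger.

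\emph{Step 2: filtrations.} The Thom isomorphism gives
\[
Y:=ko\wedge DW\simeq ko\vee ko\wedge D(\R P^{r-1}).
\]
Filter the Adams $E_2$-term of the second summand by cells. In stem zero, a cell of dimension $i\equiv1,2\bmod8$ contributes one class. A cell of dimension $i\equiv0\bmod4$ contributes an $h_0$-tower, all of which except the bottom class is cancelled by the cell of dimension $i-1$. This leaves at most one class in each filtration $1,\dots,f$. The abutment has order $2^f$, so all these classes survive. Thus no $d_m$ with $m\ge2$ leaves stem zero of $Y$. Moreover, $2^v\lambda u$ has filtration exactly $v+1$ if it is nonzero.

By hypothesis, there is a class of odd degree in $\pi_0(DW/DW_{e+1})$. Consider its image in $\pi_0(Y/Y_{e+1})$. The obstruction to lifting an element from $Y/Y_{m+1}$ to $Y/Y_{m+2}$ is a boundary in the spectral sequence, hence a $d_1$-boundary. It can therefore be removed without changing the image in $Y/Y_m$. We obtain $y\in\pi_0Y$ of odd degree whose image in $\pi_0(Y/Y_e)$ comes from $\pi_0(DW/DW_e)$.

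\emph{Step 3: an operation of high filtration.} We construct maps
\[
ko\xrightarrow{\ \varphi\ }Z\xrightarrow{\ g\ }ko
\]
such that $Z$ is $4k$-connective, $g$ has Adams filtration at least $4k-1$, and $g\varphi$ acts on $\pi_{4k}ko$ with valuation $4k-1$. The connective covers of $ko$ have cyclic mod two cohomology \cite{Sto63}. So each of the maps between consecutive distinct covers is zero in cohomology. For $k=1$, we take for $\varphi$ the lift of $\psi^3-1$ to $Z=\tau_{\ge4}ko=\Sigma^4ksp$.

For $k\ge2$ we use Mahowald's splitting of left $ko$-modules
\[
ko\wedge ko\simeq\bigvee_{i\ge0}\Sigma^{4i}ko\wedge B_i,
\]
where the $B_i$ are integral Brown--Gitler spectra \cite[\S2]{Mah81}. As $k\ge2$ is a power of two, $ko\wedge B_k$ is the sum of an Eilenberg--MacLane spectrum with $\F_2$-coefficients and the $(2k-1)$-st stage $Z'$ of the minimal Adams resolution of $ko$ [ibid.]. Let $\varphi$ be the right unit followed by the projection to $Z=\Sigma^{4k}Z'$. Let $g$ be the composite
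\[
\Sigma^{4k}Z'\to\Sigma^{4k}ko=\tau_{\ge4k}ko\to ko .
\]
It has filtration at least $(2k-1)+2k$, and valuation $2k-1$ on $\pi_{4k}$. On $\pi_{4k}$, the map $\varphi$ is the Hurewicz map to $H_{4k}(ko;\Z)$ modulo torsion, which has valuation $2k$ \cite{Ada61}. This completes the construction.

The ring of stable operations on $KO$ is $\Z_2[[\psi^3-1]]$, so after inverting the Bott class we have $g\varphi=\sum_lc_l\Phi_l$ with $c_l\in\Z_2$. Since $g\varphi$ vanishes on $\pi_{4i}$ for $0\le i<k$, we get $c_l=0$ for $l<k$. The operation $\Phi_k$ also has valuation $4k-1$ on $\pi_{4k}$, so $c_k$ is a unit. By Step 1, $g\varphi(y)$ is a unit multiple of $2^v\lambda u$.

Finally, $\varphi$ vanishes on the unit of $ko$. By Step 2, $\varphi(y)$ has filtration at least $e$. Hence $g\varphi(y)$ has filtration at least $e+4k-1=v+2$. It follows that $2^v\lambda u=0$, that is, $f\le v$.
\end{proof}

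\section{Vector fields}\label{Sec:VF}

Let $n\ge3$, $2^{j-1}<n\le2^j$, and $S=S^{n-1}$. Let $V_r(\A^n)$ be the variety of $r\times n$ matrices of rank $r$. The sphere has $r-1$ independent vector fields if and only if $x\colon S\to\A^n\setminus0$ is the first row of a map $S\to V_r(\A^n)$.

\subsection{The class of the sphere}

Let $F$ be as in Section \ref{Sec:Coeff}, and let $U$ be the fiber of $\Sigma^\infty S_+\to\Sph$. Collapsing the complement of $b=(1,0,\dots,0)$ gives a map $U\to T^{n-1}$.

\begin{lem}\label{sphere}
The map $\cI\wedge U\to\cI\wedge T^{n-1}$ is an equivalence. The resulting map
\[
[U,E]\to[T^{n-1},\cI\wedge E]
\]
is bijective if $E\in SH(F)$ is $2^{j-1}$-connective.
\end{lem}

\begin{proof}
Stereographic projection identifies the complement of $\{x_1=1\}$ in $S\setminus b$ with the complement of $\{1+\sum y_i^2=0\}$ in $\A^{n-1}$. Both closed subschemes are smooth and map to $X$. By purity, $\cI\wedge(S\setminus b)_+\simeq\cI$, which proves the first claim.

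For the second, it suffices to show that $\cX\wedge U^\vee$ is $(1-2^{j-1})$-connective. Now $\cX$ is a colimit of powers of $X$, and connectivity over a scheme can be checked at its points \cite[Prop.~B.3]{BH21}. So it suffices to bound the connectivity of $U^\vee$ over a field where $X$ has a point.

There the form $n\langle1\rangle$ contains $i=n-2^{j-1}$ hyperbolic planes, so $S$ has an equation $\sum_{l\le i}u_lv_l+q(y)=1$. The open set $\{u\ne0\}$ is an affine bundle over $\A^i\setminus0$. Its complement is $\A^i\times S'$, where $S'=\{q=1\}$, and has trivial normal bundle. Thus $U$ is an extension of $T^i\wedge S'_+$ by $\Sigma^{-1}T^i$. The dual of the first is $(-i-\dim S')$-connective, and $i+\dim S'=2^{j-1}-1$ when $S'$ is nonempty. The dual of the second is $(1-i)$-connective, and $i\le2^{j-1}$.
\end{proof}

In particular, a map $z\colon S\to\A^n\setminus0$ has a class $[z]\in\cR_1(F)$. By Theorem \ref{comp}(4), this class determines $z$ up to homotopy.

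\begin{lem}\label{class}
Over $\Q$, the image of $[z]$ in $M_1(\Q)=\F_2$ is the parity of the degree of $z_\R$. Over a field of level $2^{j+e}$, the class $[x]$ is an odd multiple of $\rho$.
\end{lem}

\begin{proof}
The first claim holds because $\rho$ and $\eta$ realize to $\pm1$ and $\pm2$. The map $x_\R$ has degree one. We have $\cR_w(\Q)=\Z\rho^w+\eta\cR_{w+1}(\Q)$ for $w\ge0$, and $\eta\rho=-2$. So for every $N\ge1$, the class $[x]$ is an odd multiple of $\rho$ modulo $\eta^N\cR_{N+1}(\Q)$. This subgroup vanishes over $F$ for large $N$.
\end{proof}

Odd integers are units in $\cR(F)$ when $F$ has finite level, since $2^{e+1}=(-\rho\eta)^{e+1}=0$.

\subsection{Fields of level less than $2n$}

\begin{prop}\label{small}
If $s(F)<2n$, then the tangent bundle of $S_F$ is trivial.
\end{prop}

\begin{proof}
Suppose that $s(F)<n$; this includes all fields of odd characteristic. After a linear change of coordinates, $S$ is given by $uv+q(y)=1$. The row $(u,v,y)$ has the unimodular proper subrow $(u,y)$, so it is the first row of an invertible matrix.

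Otherwise $s(F)=2^j$. Then $[x]=0$ by Lemmas \ref{zero}(2) and \ref{class}, so $x$ is null-homotopic. The tangent bundle is classified by the composite of $x$ with $\A^n\setminus0\to BGL_{n-1}$, and Theorem \ref{comp}(4) applies.
\end{proof}

\subsection{Fields of finite level at least $2n$}

Let $s(F)=2^{j+e}$ with $e\ge1$.

\begin{prop}\label{nec}
Suppose that $S_F$ has $r-1$ independent vector fields. Then $(n,r)$ is $(e-1)$-reducible. If $r\le2^{j-1}$, then it is $e$-reducible.
\end{prop}

\begin{proof}
We use the algebraic form of a construction from \cite{Ati61}. Let $p$ be the structure map of $\mathbb P^{r-1}$ and put $D=p_*\mathrm{Th}(\cO(1)^n)$. This is dual to the Thom spectrum of $-\cO(1)^n$. It has cells $T^{n-i}$ for $0\le i<r$, and $D_\R=\Sigma P^{n-1}_{n-r}$. Restriction to a point of $\mathbb P^{r-1}$ is the projection $D\to T^n$ to the top cell. Write its fiber as $T^n\wedge C$, and let $\theta\in\pi_{-1,0}(C)$ be the attaching map.

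An $r\times n$ matrix of rank $r$ restricts to an injection on every line in $\A^r$. So the vector fields give a map $S\times\mathbb P^{r-1}\to\cO(1)^n\setminus0$ over $\mathbb P^{r-1}$. By adjunction we get a map $U\to\Sigma^{-1}D$ which lifts $x\colon U\to\Sigma^{-1}T^n$. Hence $\theta\circ x=0$, and Lemma \ref{class} gives $\rho\theta=0$ in $\Pi^F_{-1,1}(C)$.

If $r\le2^{j-1}$, we conclude by Theorem \ref{tower}(1) and Section \ref{stunted}. In general $r\le2^j$. We then map to $\cI_{j+1}$ and apply Theorem \ref{tower}(1) with $(j+1,e-1)$ in place of $(j,e)$.
\end{proof}

\begin{prop}\label{suf}
If $r\le n-2^{j-1}$ and $(n,r)$ is $e$-reducible, then $S_F$ has $r-1$ independent vector fields.
\end{prop}

\begin{proof}
Put $k=n-r$, so that $k\ge2^{j-1}\ge2$ and $2k\ge n$. For $k\le i\le n$ put $V^{(i)}=V_{i-k}(\A^i)$. There are motivic fiber sequences $V^{(i-1)}\to V^{(i)}\to\A^i\setminus0$ \cite{AHW}. Their bases are suspensions, so they give Wang cofiber sequences
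\begin{equation}\label{wang}
V^{(i-1)}\to V^{(i)}\to S^{2i-1,i}\wedge V^{(i-1)}_+ .
\end{equation}
By induction, $V^{(i)}$ is weakly $S^{2k+1,k+1}$-cellular, and in particular $k$-connective.

\emph{Step 1: a skeleton.} We construct spectra $P^{(i)}$ over $\Q$, with cells $S^{2l-1,l}$ for $k<l\le i$, and maps $P^{(i)}\to\Sigma^\infty V^{(i)}$ with $(2k+1)$-connective cofiber. Start with $P^{(k)}=0$. The bottom cell of the third term of \eqref{wang} is attached by a map $S^{2i-2,i}\to\Sigma^\infty V^{(i-1)}$. This map lifts to $P^{(i-1)}$ since $i-2\le2k$. Let $P^{(i)}$ be the cofiber of the lift. The remaining part $S^{2i-1,i}\wedge V^{(i-1)}$ is zero for $i=k+1$ and is $(2k+1)$-connective for larger $i$, as required.

Put $C=\Sigma^{1-2n,-n}P^{(n-1)}$, and let $\theta\in\pi_{-1,0}(C)$ be the last attaching map. The cells of $C$ are $T^{-i}$ with $1\le i\le r-1\le d$.

\emph{Step 2: the stable lift.} James's map $P^{n-1}_{n-r}\to V_r(\R^n)$ has degree one on the top cell \cite{Jam76}. The cofiber of $P^{(n)}_\R\to\Sigma^\infty V_r(\R^n)$ is $(n+1)$-connective. So the criterion of Section \ref{stunted} passes from $P^{n-1}_{n-r}$ to $P^{(n)}_\R$, and $\theta_\R$ has Adams filtration at least $e+1$.

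The obstruction to lifting $x$ to $P^{(n)}$ is $\theta\circ x\in[U,\Sigma P^{(n-1)}]$. By Theorem \ref{tower}(2) and Lemmas \ref{sphere} and \ref{class}, it lifts to
\[
[U,\overline{MGL}^{\wedge N}\wedge\Sigma P^{(n-1)}]
\]
for every $N$; Lemma \ref{sphere} applies because these targets are $(k+1)$-connective. The spectrum $\overline{MGL}^{\wedge N}$ is $N$-effective, and $U^\vee\wedge\Sigma P^{(n-1)}$ is compact. So $\theta\circ x=0$ by Theorem \ref{comp}(2). Thus $x$ lifts stably to $V^{(n)}=V_r(\A^n)$.

\emph{Step 3: destabilization.} By Theorem \ref{comp}(3), the obstructions to lifting a map $S\to\Omega^\infty\Sigma^\infty V^{(n)}$ to $V^{(n)}$ lie in Nisnevich cohomology of $S$ in degrees at least $2k$. They vanish since $2k>\dim S$. By Theorem \ref{comp}(4), the first row of the resulting map $S\to V^{(n)}$ is homotopic to $x$. The classifying map of the tangent bundle therefore factors through $BGL_{n-r}$, and the tangent bundle has a free summand of rank $r-1$.
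\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Suppose that $n$ is not a power of two. Then $2^a\le n-2^{j-1}$ and $2^a+1\le2^{j-1}$. For $r\le2^a$, apply Propositions \ref{nec} and \ref{suf}. For $r=2^a+1$, and hence for all larger $r$, both conditions fail by Propositions \ref{lower}(1) and \ref{nec}.

Suppose that $n=2^j$. Propositions \ref{nec} and \ref{suf} cover $r\le n/2$, so let $e\ge4$. If $n\ge32$, then Proposition \ref{upper} shows that a $4$-reducible pair has $r\le n/4+4<n/2$. So both conditions fail for $r\ge n/2$.

For $r\le\RH(n)$ both conditions hold, since real vector fields split off the top cell of $P^{n-1}_{n-r}$ stably \cite{Ati61}. This settles $n=4$ and $n=8$. For $n=16$, it remains to note that $(16,10)$ is not $3$-reducible by Proposition \ref{upper}. So both conditions fail for $r\ge10$, by the first part of Proposition \ref{nec}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
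By Theorem \ref{B}, $\spn S_F+1$ is the largest $r$ such that $(n,r)$ is $e$-reducible. It lies between $\RH(n)$ and $2^a$, and these agree for $a\le3$. Parts (1) and (2) now follow from Propositions \ref{lower} and \ref{upper}. For (3) with $a\ge4$, apply Proposition \ref{upper} with $e=a-1$, where $v=a$.
\end{proof}

\subsection{Powers of two}

The last case of Theorem \ref{A} lies outside the stable range. We treat it by a second base change from $\Q$.

\begin{prop}\label{power}
If $n=2^j\ge16$ and $2n\le s(F)<\infty$, then the tangent bundle of $S_F$ is not trivial.
\end{prop}

\begin{proof}
The $n$-th Chern class defines a homomorphism
\[
\gamma_F\colon K_1(S_F)\to H^{2n-1,n}(S_F;\Z/2)\to M_1(F),
\]
natural in $F$, where the second map comes from Lemma \ref{sphere}. For an invertible $n\times n$ matrix $g$ over $S_F$, the class $\gamma_F(g)$ is the image of $[g_1]$, where $g_1$ is the first row; see \cite{Wil12}. If the tangent bundle is trivial, then $x$ is such a first row. The image of $[x]$ is $\rho\ne0$, so it suffices to show that $\gamma_F=0$.

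Since $\dim S=n-1$, every element of $K_1(S_\Q)$ is represented by an $n\times n$ matrix $g$. The parity of the degree of $(g_1)_\R$ is the Stiefel--Whitney class $w_n$ of the bundle on $S^n$ with clutching function $g_\R$. This vanishes by \cite{BM58}. So $\gamma_\Q=0$ by Lemma \ref{class}.

Write $S=Y\setminus X$, where $Y$ is the projective closure. As $8$ divides $n$, the even Clifford algebras of $X$ and $Y$ are split over $\Q$. By \cite{Swa85}, we have $K_i(X_F)=K_0(X_\Q)\otimes K_i(F)$, and likewise for $Y$. Consider the localization sequence
\[
K_1(Y_F)\to K_1(S_F)\to K_0(X_F)\to K_0(Y_F).
\]
Its last map is independent of $F$. So $K_1(S_F)$ is generated by the image of $K_1(S_\Q)$ and by $K_0(S_\Q)\cdot F^\times$. The cokernel of the last map is $K_0(S_F)$, and the same description holds over $\bar\Q$. There $S$ is an affine bundle over $\A^{n/2}\setminus0$, so $K_0(S_\Q)=\Z$. Finally, $\gamma_F$ vanishes on $F^\times$ because $H^{2n-1,n}(F;\Z/2)=0$. Thus $\gamma_F=0$.
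\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The Hurwitz--Radon matrices handle $n\in\{1,2,4,8\}$, and Proposition \ref{small} handles $s(F)<2n$. Suppose that neither condition holds. If $F$ is formally real, apply \cite{BM58,Ker58}. If $s(F)$ is finite and $n$ is a power of two, apply Proposition \ref{power}. Otherwise, Theorem \ref{B} and Proposition \ref{lower}(1) give $\spn S^{n-1}_F\le2^a-1<n-1$.
\end{proof}

\appendix

\section{Tables}\label{Sec:Tab}

The table lists $\spn S^{n-1}_F$ for $s(F)=2^{j+e}$. An interval is shown where the results above give only bounds. The last column also applies to formally real fields.

\begin{center}
\begin{tabular}{rrccccc}
\toprule
$n$ & $2^j$ & $e\le0$ & $e=1$ & $e=2$ & $e=3$ & $e\ge4$\\
\midrule
3 & 4 & 2 & 0 & 0 & 0 & 0\\
6 & 8 & 5 & 1 & 1 & 1 & 1\\
12 & 16 & 11 & 3 & 3 & 3 & 3\\
16 & 16 & 15 & 8--14 & 8--14 & 8--14 & 8\\
24 & 32 & 23 & 7 & 7 & 7 & 7\\
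48 & 64 & 47 & 15 & 8--15 & 8 & 8\\
96 & 128 & 95 & 31 & 15--31 & 9--17 & 9\\
\bottomrule
\end{tabular}
\end{center}

\end{document}
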